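\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb,geometry,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\dd}{\mathrm d}
\newcommand{\na}{\nabla}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assu}{Assumption}
\newtheorem{rem}{Remark}
\newtheorem{Example}{Example}

\title{Global convergence rates for Wasserstein gradient flows with multiple stationary solutions, down to zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Wasserstein gradient flow of $R(\int\varphi\,\dd\mu)$, which describes the training of a wide neural network on a finite data set. For a convex $R$ and a homogeneous $\varphi$, Chizat and Bach proved that the flow started from a well-spread measure reaches a global minimizer, \emph{provided that it converges}. We determine the status of this proviso. When $\varphi$ and $R$ are tame (for instance semi-algebraic), we prove that the energy satisfies a \L{}ojasiewicz inequality at every level, on balls of the Wasserstein space and thus uniformly in the number of particles. Every bounded solution then converges, even if $R$ is not convex. For a convex $R$ and any positive weight decay, global convergence becomes unconditional, with a rate faster than $1/t$. A system of $N$ particles converges at the same rate to an exact global minimizer, with probability exponentially close to one. The rate also persists at small temperature, up to an additive error and without any Arrhenius factor. In the opposite direction, we construct a $\mathcal C^\infty$ example which satisfies all the hypotheses of Chizat and Bach except convergence, and whose energy does not tend to the minimum.
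\end{abstract}

\section{Introduction}

\subsection{Motivation}

This work deals with the McKean--Vlasov equation
\begin{equation}\label{eq:MV}
\partial_t\rho_t=\na\cdot\left(\sigma^2\na\rho_t+\rho_t\na E_{\rho_t}\right)
\end{equation}
on $\R^d$, where $\sigma\geqslant0$ and $E_\mu$ is the linear derivative of a parametric energy:
\begin{equation}\label{eq:energy}
\cE(\mu)=R(\varphi(\mu)),\qquad \varphi(\mu)=\int_{\R^d}\varphi\,\dd\mu,\qquad E_\mu(x)=\na R(\varphi(\mu))\cdot\varphi(x).
\end{equation}
Here $\varphi:\R^d\to\R^n$ and $R:\R^n\to\R$. A potential term $\int V\dd\mu$ is included by adding a coordinate to $\varphi$.

For $\sigma>0$, Monmarch\'e and Reygner \cite{MR} obtain exponential convergence near a stable stationary solution from a local Polyak--\L{}ojasiewicz inequality, and they give a criterion for this inequality for energies of the form \eqref{eq:energy}. One of their motivations is the training of wide neural networks. In that problem one starts far from any minimizer, and $\sigma$ is small or zero. However, their criterion rests on a log-Sobolev inequality whose constant is in general exponentially large in $1/\sigma^2$. The global rates known for a convex $R$ \cite{ChizatMFL,NWS} have the same defect. At $\sigma=0$, equation \eqref{eq:MV} has many stationary solutions even when $R$ is convex, since each critical point of a network of finite width provides one.

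The reference result at $\sigma=0$ is due to Chizat and Bach \cite[Theorem 3.3]{CB18}. Suppose that $R$ is convex, that $\varphi$ is regular and $2$-homogeneous, and that the support of $\rho_0$ surrounds the origin. \emph{If} $\rho_t$ converges, then its limit is a global minimizer. As far as we know, it has remained open whether the convergence assumption can be dropped. We show that it can for tame regularized energies, and that it cannot for smooth ones.

Here is what we obtain in a concrete case. Take a data set $(\xi_k,y_k)_{1\leqslant k\leqslant n_0}$ and the two-layer network with squared ReLU activation
\begin{equation}\label{eq:network}
f_\mu(\xi)=\int\left[(w\cdot\xi)_+^2-(w'\cdot\xi)_+^2\right]\mu(\dd x),\qquad x=(w,w'),
\end{equation}
a variant of a model of \cite{CB20}. Train it with the square or the logistic loss and a weight decay $\lambda>0$:
\begin{equation}\label{eq:loss}
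\cE(\mu)=\frac1{n_0}\sum_{k=1}^{n_0}\mathrm{loss}\left(f_\mu(\xi_k),y_k\right)+\lambda\int|x|^2\mu(\dd x).
\end{equation}
We write $\cW_2$ for the quadratic Wasserstein distance on $\cP_2(\R^d)$.

\begin{prop}\label{prop:network}
Consider \eqref{eq:network}--\eqref{eq:loss} with any data set and any $\lambda>0$, and let $\rho_0$ be a non-degenerate centered Gaussian law. There exist $C,c,\kappa,\sigma_0>0$ such that the following holds.
\begin{enumerate}
\item If $\sigma=0$, then $\rho_t$ converges to a global minimizer $\rho_\infty$ of $\cE$ and, for all $t\geqslant0$,
\[\cE(\rho_t)-\inf\cE\leqslant C(1+t)^{-1-\kappa},\qquad \cW_2(\rho_t,\rho_\infty)\leqslant C(1+t)^{-\kappa/2}.\]
\item If $N$ neurons are drawn independently from $\rho_0$ and trained by gradient flow then, with probability at least $1-Ce^{-cN}$, their empirical measure also converges to a global minimizer, with the same bounds.
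\item If $0<\sigma\leqslant\sigma_0$, then $\cE(\rho_t)-\inf\cE\leqslant C\left((1+t)^{-1-\kappa}+\sigma\right)$ for all $t\geqslant0$.
\end{enumerate}
\end{prop}

There is no non-degeneracy condition on the data or on the minimizers, and no condition on the scale of $\rho_0$. In the second point, the infimum is over all probability measures and there is no error term depending on $N$. The proof is completed in Section~\ref{sec:networks}.

\subsection{The strategy in finite dimension}

Let $F$ be analytic on $\R^m$ and let $\dot x_t=-\na F(x_t)$ be a bounded trajectory, with $F(x_t)\downarrow c$. By the inequality of \L{}ojasiewicz \cite{Loj}, there is $\vartheta<1$ such that $|F-c|^\vartheta\leqslant C|\na F|$ near the level $c$, on bounded sets. For large $t$, this gives
\[|\dot x_t|\leqslant-\frac{C}{1-\vartheta}\frac{\dd}{\dd t}\left(F(x_t)-c\right)^{1-\vartheta},\]
so the trajectory has finite length and converges. The case $\vartheta=1/2$, near a local minimizer, is the model followed in \cite{MR}.

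This argument applies to a network of width $N$, but $C$ and $\vartheta$ may depend on $N$, so it says nothing about the mean-field flow. Simon's extension to infinite dimension \cite{Simon} requires a Hessian of Fredholm type. The entropy provides one when $\sigma>0$, but nothing does when $\sigma=0$.

\subsection{Extension to the Wasserstein space}

Our proof has three steps.
\begin{enumerate}
\item A \L{}ojasiewicz inequality compares two numbers attached to $\mu$: its energy and its dissipation. Both are determined by finitely many integrals against $\mu$. By Carath\'eodory's theorem, they coincide with the energy and dissipation of a measure with $n+3$ atoms. We do not follow these atoms in time, and use them only to prove a static inequality.
\item The weights of the atoms are not dynamical variables, so the dissipation does not a priori control the derivative of the energy with respect to them. Homogeneity converts weights into positions. The inequality for $n+3$ particles then implies the same inequality for all measures, and bounded solutions have finite length.
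\item Finite length implies that the potential $E_{\rho_t}$ has finite total variation in time. If its limit were negative somewhere, some particles would stay forever in a region where it is negative, and they would go to infinity. Hence the limit is non-negative, which is the optimality condition when $R$ is convex.
\end{enumerate}

\subsection{Main contributions and organization}

\begin{itemize}
\item Theorem~\ref{thm:Loj} is the \L{}ojasiewicz inequality on balls of the Wasserstein space.
\item Theorem~\ref{thm:main} shows that bounded solutions converge, and that they reach a global minimizer when $R$ is convex and $\rho_0$ is well spread. It covers $2$-homogeneous neurons, and bounded activations in the usual parametrization. Proposition~\ref{prop:deep} extends the convergence to residual networks with several layers.
\item Theorem~\ref{thm:rates} gives global rates. All the spurious critical levels are passed in a time which is logarithmic in the initial density.
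\item Theorem~\ref{thm:counter} shows that global convergence is false for $\mathcal C^\infty$ neurons.
\item Propositions~\ref{prop:particles} and~\ref{prop:noise} treat finitely many particles, discrete time and positive temperature.
\end{itemize}
Section~\ref{sec:general} contains the general theory and Section~\ref{sec:rates} the rates and examples. The counter-example is built in Section~\ref{sec:counter}, and Section~\ref{sec:particles} concerns particles and noise.

Several questions stay open. We need $n<\infty$, which excludes most population losses. Without weight decay, we only prove that the solution converges or that its moments are unbounded. Our constants are not explicit, and may depend badly on $d$ and on the data. Finally, the exact ReLU is excluded because its derivative is discontinuous; for this activation, wide networks can converge to spurious points \cite{BF}.

Let us finish with earlier work. The mechanism of the third step is that of \cite{CB18}; finite variation allows us to make it quantitative and to dispense with a Sard-type condition. Wojtowytsch \cite{Woj} weakens the assumption of \cite{CB18} to the convergence of the potential $E_{\rho_t}$. Chizat \cite{ChizatSparse} proves global convergence with a rate when the minimizer is non-degenerate and the transport of mass is slow enough compared with its growth. Carath\'eodory's theorem is a standard way to bound the width of an optimal network \cite{RSSZ}, and o-minimal methods are used at fixed width in \cite{JT}. The new point here is to preserve the dissipation together with the energy. Consequences of \L{}ojasiewicz inequalities in metric spaces are studied in \cite{BB,HM}. Such inequalities are proved at positive temperature in \cite{CJS}, and for a regularized model of deep network in \cite{Isobe}; they are related to $N$-particle log-Sobolev inequalities in \cite{Mon26}. For the local theory of particle systems at positive temperature, see \cite{Mon25,CC}, and for a zero-temperature flow of infinite rank, see \cite{RSW}.

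\section{Convergence with \L{}ojasiewicz inequalities}\label{sec:general}

Until Section~\ref{sec:particles}, $\sigma=0$. The goal of this section is Theorem~\ref{thm:main}.

\subsection{General settings, assumptions and notations}

Let $d\geqslant2$ and let $\Sp$ be the unit sphere of $\R^d$, with the Euclidean distance. Set
\[\cD(\mu)=\int|\na E_\mu|^2\dd\mu,\qquad M_p(\mu)=\Big(\int|x|^p\dd\mu\Big)^{1/p},\qquad\cB_p(\varrho)=\{\mu:\ M_p(\mu)\leqslant\varrho\}.\]
We call $\mu$ stationary if $\cD(\mu)=0$.

\begin{assu}[regularity]\label{assu:reg}
The functions $\varphi$ and $R$ are $\mathcal C^1$ with locally Lipschitz gradients, $|\na\varphi(x)|\leqslant C(1+|x|)$ for some $C$, and $\cE$ is bounded below on $\cP_2(\R^d)$.
\end{assu}

\begin{assu}[scaling]\label{assu:scal}
One of the following holds.
\begin{itemize}
\item[\rm(H)] $\varphi(sx)=s^2\varphi(x)$ for all $s\geqslant0$ and $x\in\R^d$. In this case we set $p=2$.
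\item[\rm(L)] $x=(a,w)\in\R\times\R^{d-1}$ and $\varphi(x)=a\,\varsigma(w)$, with $\varsigma$ and $\na\varsigma$ bounded. In this case $p>2$ is arbitrary.
\end{itemize}
\end{assu}

These are the two kinds of homogeneity considered in \cite{CB18}. Euler's identity gives $E_\mu=\frac12x\cdot\na E_\mu$ under (H) and $E_\mu=a\,\partial_aE_\mu$ under (L). In both cases,
\begin{equation}\label{eq:Euler}
|E_\mu(x)|\leqslant|x|\,|\na E_\mu(x)|.
\end{equation}

An o-minimal structure is a class of subsets of the spaces $\R^m$ which contains the algebraic sets, is stable under Boolean operations, products and projections, and whose subsets of $\R$ are finite unions of intervals and points. A function is definable if its graph belongs to the class. Sums, products, quotients, compositions and derivatives of definable functions are definable. We use two such structures, for which we refer to \cite{vdDM}. The structure $\R_{\rm an}$ contains the semi-algebraic functions and the restrictions of analytic functions to compact cubes. In it, every function of one variable which is not eventually zero is equivalent at $0^+$ to a multiple of a power. The larger structure $\R_{\rm an,exp}$ also contains the exponential on the whole line.

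\begin{assu}[tameness]\label{assu:tame}
The function $\varphi$ and the restrictions of $R$ to compact cubes are definable in a common o-minimal structure. We speak of the subanalytic case when this structure is $\R_{\rm an}$.
\end{assu}

The only substantial result that we import is the following.

\begin{thm}[Kurdyka {\cite[Theorem 1]{Kur}}]\label{thm:Kur}
Let $\mathcal U\subset\R^m$ be open and bounded, and let $F:\mathcal U\to(0,\infty)$ be $\mathcal C^1$ and definable. There exist $\varepsilon>0$ and a definable, positive, increasing $\mathcal C^1$ function $\psi$ on $(0,\varepsilon)$ such that $\psi'(F(x))|\na F(x)|\geqslant1$ whenever $F(x)<\varepsilon$.
\end{thm}

Since $\psi$ is positive and increasing, $\psi'$ is integrable near $0$.

By a solution of \eqref{eq:MV} we mean a $\cW_2$-continuous curve $(\rho_t)_{t\geqslant0}$ such that $\rho_t$ is the image of $\rho_0$ by the flow $X_t$ of the field $-\na E_{\rho_t}$. Under Assumption~\ref{assu:reg}, this field is locally Lipschitz with linear growth, so $X_t$ is a homeomorphism of $\R^d$. Differentiating $\int\varphi(X_t)\dd\rho_0$ and using Minkowski's inequality, we get, for $s\leqslant t$,
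\begin{equation}\label{eq:dissip}
\frac{\dd}{\dd t}\cE(\rho_t)=-\cD(\rho_t),\qquad \cW_2(\rho_s,\rho_t)\leqslant\|X_t-X_s\|_{L^2(\rho_0)}\leqslant\ell(s,t):=\int_s^t\sqrt{\cD(\rho_u)}\,\dd u.
\end{equation}
Moreover $\cE$ and $\cD$ are $\cW_2$-continuous. As long as $\rho_t\in\cB_2(\varrho)$, the vector $r_t=\na R(\varphi(\rho_t))$ is bounded and Lipschitz in $t$, with
\begin{equation}\label{eq:rdot}
|\dot r_t|\leqslant C_\varrho\sqrt{\cD(\rho_t)}\qquad\text{for almost every }t.
\end{equation}

Under (H), $\na\varphi$ is globally Lipschitz by scaling. Hence, on any probability space, the map $X\mapsto\na E_{\mathrm{Law}(X)}(X)$ is Lipschitz on bounded subsets of $L^2$, with constants independent of the space. It is the gradient of $X\mapsto\cE(\mathrm{Law}(X))$. By the Cauchy--Lipschitz theorem, each $\rho_0\in\cP_2(\R^d)$ gives a unique solution, which is global since $\ell(0,t)^2\leqslant t(\cE(\rho_0)-\inf\cE)$. Under (L) we do not discuss well-posedness, and our statements hold for any solution.

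\subsection{A non-linear \L{}ojasiewicz inequality}

\begin{lem}\label{lem:compress}
Under Assumption~\ref{assu:reg}, let $p\geqslant2$ and $M_p(\mu)<\infty$. There is a probability measure $\mu'=\sum_{i=1}^{n+3}m_i\delta_{x_i}$, with all $m_i>0$, such that
\[\varphi(\mu')=\varphi(\mu),\qquad\cD(\mu')=\cD(\mu),\qquad M_p(\mu')=M_p(\mu).\]
\end{lem}

\begin{proof}
The function $h=(\varphi,|\na E_\mu|^2,|\cdot|^p)$ is $\mu$-integrable, with values in $\R^{n+2}$. The mean of an integrable vector belongs to the convex hull of its range \cite{Richter}. Indeed, otherwise the range lies on one side of a hyperplane through the mean, so the vector is almost surely in this hyperplane, and one concludes by induction on the dimension. Carath\'eodory's theorem then gives $\mu'$ with at most $n+3$ atoms and $\int h\,\dd\mu'=\int h\,\dd\mu$. We repeat atoms if necessary. Since $\varphi(\mu')=\varphi(\mu)$, we have $E_{\mu'}=E_\mu$, and therefore $\cD(\mu')=\int|\na E_\mu|^2\dd\mu'=\cD(\mu)$.
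\end{proof}

\begin{thm}\label{thm:Loj}
Under Assumptions~\ref{assu:reg}, \ref{assu:scal} and \ref{assu:tame}, let $\varrho>0$. There exist a finite set $\mathcal C\subset\R$ and an integrable function $\varpi:\R\to[0,\infty)$ such that
\begin{equation}\label{eq:Loj}
\forall\mu\in\cB_p(\varrho)\text{ with }\cE(\mu)\notin\mathcal C,\qquad\varpi(\cE(\mu))\sqrt{\cD(\mu)}\geqslant1.\tag{\textbf{\L}}
\end{equation}
In particular, $\cE$ takes finitely many values on the stationary measures of $\cB_p(\varrho)$. In the subanalytic case, for every $c\in\R$ there exist $\varepsilon,C>0$ and $\vartheta\in(1/2,1)$ such that
\begin{equation}\label{eq:power}
\forall\mu\in\cB_p(\varrho)\text{ with }|\cE(\mu)-c|\leqslant\varepsilon,\qquad|\cE(\mu)-c|^\vartheta\leqslant C\sqrt{\cD(\mu)}.
\end{equation}
\end{thm}

\begin{proof}
\emph{Step 1: reduction to finite dimension.} We construct a bounded definable $\mathcal C^1$ function $F$ on a bounded open set $\mathcal U$, and a constant $C_0$, such that
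\begin{equation}\label{eq:model}
\forall\mu\in\cB_p(\varrho),\ \exists z\in\mathcal U,\qquad F(z)=\cE(\mu),\quad|\na F(z)|\leqslant C_0\sqrt{\cD(\mu)}.
\end{equation}
By Lemma~\ref{lem:compress}, it is enough to consider $\mu=\sum_{i=1}^{n+3}m_i\delta_{x_i}$ with $m_i>0$.

Under (H), let $F(z)=R(\sum_i\varphi(z_i))$ on the open ball of radius $\varrho+1$ of $(\R^d)^{n+3}$, and take $z_i=\sqrt{m_i}\,x_i$. Then $|z|=M_2(\mu)$, $F(z)=\cE(\mu)$ and $\na_{z_i}F(z)=\sqrt{m_i}\,\na E_\mu(x_i)$. Thus $|\na F(z)|^2=\cD(\mu)$.

Under (L), choose an integer $j$ with $j(p-2)\geqslant2$ and set $k=2j+2$, so that $k\leqslant jp$. Let
\[F(s,y)=R\Big(\sum_is_i^k\varphi(s_i^{-j}y_i)\Big),\qquad0<s_i<2,\quad|y_i|<\varrho+1.\]
The argument of $R$ is bounded, because $\varphi$ has at most quadratic growth and $k\geqslant2j$. Take $s_i=m_i^{1/k}\leqslant1$ and $y_i=s_i^jx_i$. Then $|y_i|^p\leqslant m_i|x_i|^p\leqslant\varrho^p$ and $F(s,y)=\cE(\mu)$. Using \eqref{eq:Euler} and $s_i^{k-1-j}=\sqrt{m_i}$, we find
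\begin{align*}
|\na_{y_i}F|&=s_i^{k-j}|\na E_\mu(x_i)|\leqslant\sqrt{m_i}\,|\na E_\mu(x_i)|,\\
|\partial_{s_i}F|&=s_i^{k-1}\left|kE_\mu(x_i)-jx_i\cdot\na E_\mu(x_i)\right|\leqslant(k+j)\varrho\sqrt{m_i}\,|\na E_\mu(x_i)|.
\end{align*}
This proves \eqref{eq:model}.

\emph{Step 2: conclusion.} Fix $c\in\R$. Apply Theorem~\ref{thm:Kur} to $F-c$ on $\{F>c\}$ and to $c-F$ on $\{F<c\}$, and add the two functions obtained. This gives $\varepsilon_c>0$ and a definable $\psi_c$, with $\psi_c'\geqslant0$ integrable on $(0,\varepsilon_c)$, such that
\[\psi_c'(|F-c|)|\na F|\geqslant1\qquad\text{on }\{0<|F-c|<\varepsilon_c\}.\]
The closure of $F(\mathcal U)$ is compact, so it is covered by the intervals $(c-\varepsilon_c,c+\varepsilon_c)$ for $c$ in a finite set $\mathcal C$. By \eqref{eq:model}, inequality \eqref{eq:Loj} holds with
\[\varpi(e)=C_0\sum_{c\in\mathcal C}\psi_c'(|e-c|)\one_{0<|e-c|<\varepsilon_c}.\]
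In the subanalytic case, $\psi_c'$ is integrable and behaves like a power at $0^+$. Hence $\psi_c'(u)\leqslant Cu^{-\vartheta}$ near $0$ for some $\vartheta\in(1/2,1)$, which gives \eqref{eq:power}.
\end{proof}

\begin{rem}
Some scaling assumption is necessary. If $\cE(\mu)=\int V\dd\mu$, where $V$ is a polynomial with two critical points of different heights, then the energies of the stationary measures fill an interval.
\end{rem}

\begin{lem}\label{lem:length}
In the setting of Theorem~\ref{thm:Loj}, if a solution stays in $\cB_p(\varrho)$ during $[s,t]$, then
\[\ell(s,t)\leqslant\int_{\cE(\rho_t)}^{\cE(\rho_s)}\varpi(e)\,\dd e.\]
\end{lem}

\begin{proof}
The function $u\mapsto\cE(\rho_u)$ is $\mathcal C^1$ and non-increasing, with derivative $-\cD(\rho_u)$. Thus there are finitely many times at which $\cE(\rho_u)\in\mathcal C$ and $\cD(\rho_u)>0$. At all other times, \eqref{eq:Loj} gives $\sqrt{\cD(\rho_u)}\leqslant\varpi(\cE(\rho_u))\cD(\rho_u)$. It remains to integrate and change variables.
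\end{proof}

\subsection{Growth in the negative directions}

In this subsection we work under Assumption~\ref{assu:reg} and (H), and we write $g_t=E_{\rho_t}$. For $x\neq0$ we have $X_t(x)=|X_t(x)|\,U_t(x/|x|)$, where $U_t$ is a homeomorphism of $\Sp$ and
\begin{equation}\label{eq:polar}
\partial_t\ln|X_t|^2=-4g_t(U_t),\qquad\partial_tU_t=-\na_\Sp g_t(U_t),
\end{equation}
with $\na_\Sp g(u)=\na g(u)-2g(u)u$. By \eqref{eq:rdot}, for each $\varrho$ there is $L\geqslant1$ such that, as long as $\rho_t\in\cB_2(\varrho)$,
\begin{equation}\label{eq:L}
4|g_t|\leqslant L,\qquad g_t\text{ and }\na_\Sp g_t\text{ are $L$-Lipschitz},\qquad|\partial_tg_t|\leqslant L\sqrt{\cD(\rho_t)}\qquad\text{on }\Sp.
\end{equation}
For $u\in\Sp$ and $s>0$, the initial mass around the direction $u$ is
\[\nu(u,s)=\int_{\{x\neq0,\ |x/|x|-u|\leqslant s\}}|x|^2\rho_0(\dd x).\]
We say that $\rho_0$ \emph{charges all directions} if $\nu(u,s)>0$ for all $u$ and $s$. This is the case when the support of $\rho_0$ separates two spheres centered at the origin, as is assumed in \cite{CB18}.

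\begin{lem}\label{lem:growth}
Let $0\leqslant t_1<t_2$ and $\eta\in(0,1]$. Suppose that $\rho_t\in\cB_2(\varrho)$ on $[0,t_2]$, that $\min_\Sp g_{t_1}\leqslant-3\eta$ and that $L\ell(t_1,t_2)\leqslant\eta$. Then there is $u\in\Sp$, which does not depend on $t_2$, such that
\[\varrho^2\geqslant e^{4\eta(t_2-t_1)-Lt_1}\,\nu\Big(u,\frac\eta Le^{-Lt_1}\Big).\]
\end{lem}

\begin{proof}
Choose $u$ such that $U_{t_1}(u)$ minimizes $g_{t_1}$ on $\Sp$, and let $|u'-u|\leqslant\eta e^{-Lt_1}/L$. By Gr\"onwall's lemma, $U_{t_1}$ is $e^{Lt_1}$-Lipschitz, so $g_{t_1}(U_{t_1}(u'))\leqslant-2\eta$. For almost every $t$,
\[\frac{\dd}{\dd t}g_t(U_t(u'))=-|\na_\Sp g_t(U_t(u'))|^2+(\partial_tg_t)(U_t(u'))\leqslant L\sqrt{\cD(\rho_t)}.\]
Hence $g_t(U_t(u'))\leqslant-\eta$ on $[t_1,t_2]$. By \eqref{eq:polar}, every $x$ of direction $u'$ satisfies $|X_{t_2}(x)|^2\geqslant e^{4\eta(t_2-t_1)-Lt_1}|x|^2$. We conclude by integrating with respect to $\rho_0$.
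\end{proof}

\subsection{Conclusion}

\begin{thm}\label{thm:main}
Under Assumptions~\ref{assu:reg}, \ref{assu:scal} and \ref{assu:tame}, let $(\rho_t)$ be a solution with $\sup_tM_p(\rho_t)<\infty$. Under {\rm(H)}, it is enough to assume that $M_2(\rho_t)$ does not tend to infinity.
\begin{enumerate}
\item The length $\ell(0,\infty)$ is finite, and $\rho_t$ converges for $\cW_2$ to a stationary measure $\rho_\infty$.
\item Suppose that $\rho_0$ charges all directions in case {\rm(H)}, or has full support in case {\rm(L)}. Then $E_{\rho_\infty}\geqslant0$ on $\R^d$, with equality $\rho_\infty$-almost everywhere.
\item If in addition $R$ is convex, then $\rho_\infty$ is a global minimizer of $\cE$.
\end{enumerate}
\end{thm}

\begin{proof}
We first justify the weaker hypothesis under (H). Let $\varrho=\liminf_tM_2(\rho_t)+2$ and $e_\infty=\lim_t\cE(\rho_t)$. Choose $s$ such that $M_2(\rho_s)\leqslant\varrho-1$ and $\int_{e_\infty}^{\cE(\rho_s)}\varpi<1$. As long as the solution stays in $\cB_2(\varrho)$ after time $s$, Lemma~\ref{lem:length} gives $M_2(\rho_t)\leqslant M_2(\rho_s)+\ell(s,t)<\varrho$. By continuity, it never leaves this ball.

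In both cases we may now fix $\varrho$ with $\rho_t\in\cB_p(\varrho)$ for all $t\geqslant0$. Lemma~\ref{lem:length} gives $\ell(0,\infty)\leqslant\int\varpi$, so $\rho_t$ converges by \eqref{eq:dissip}. The limit is stationary because $\cD$ is continuous and integrable along the flow. By \eqref{eq:Euler}, $E_{\rho_\infty}=0$ almost everywhere for $\rho_\infty$.

We turn to the sign of $E_{\rho_\infty}$. Under (H), suppose that $\min_\Sp E_{\rho_\infty}\leqslant-4\eta$ for some $\eta\in(0,1]$. Choose $t_1$ with $L\ell(t_1,\infty)\leqslant\eta$. Then $\min_\Sp g_{t_1}\leqslant-3\eta$, and letting $t_2\to\infty$ in Lemma~\ref{lem:growth} gives a contradiction.

Under (L), write $E_{\rho_t}(a,w)=a\,h_t(w)$. Since $\varsigma$ is bounded, \eqref{eq:rdot} gives $\|\partial_th_t\|_\infty\leqslant L\sqrt{\cD(\rho_t)}$ for some $L$. Suppose that $h_\infty\not\equiv0$. Up to replacing $(a,\varsigma)$ by $(-a,-\varsigma)$, we have $\inf h_\infty\leqslant-4\eta<0$. Choose $t_1$ with $L\ell(t_1,\infty)\leqslant\eta$. The open set $O=\{a>0,\ h_{t_1}(w)<-2\eta\}$ is not empty, so $\rho_{t_1}(O)>0$. The characteristics solve $\dot a=-h_t(w)$ and $\dot w=-a\na h_t(w)$. Consider one which is in $O$ at time $t_1$. While $a_t>0$, we have $\frac{\dd}{\dd t}h_t(w_t)\leqslant L\sqrt{\cD(\rho_t)}$, hence $h_t(w_t)\leqslant-\eta$ and $\dot a_t\geqslant\eta$. So $a_t$ stays positive and $a_t\geqslant\eta(t-t_1)$ for all $t\geqslant t_1$. This contradicts the moment bound. Thus $E_{\rho_\infty}\equiv0$.

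Finally, if $R$ is convex then, for all $\mu$,
\[\cE(\mu)-\cE(\rho_\infty)\geqslant\int E_{\rho_\infty}\dd\mu-\int E_{\rho_\infty}\dd\rho_\infty\geqslant0.\qedhere\]
\end{proof}

\section{Global rates and applications}\label{sec:rates}

\subsection{Rates in the convex case}

\begin{assu}\label{assu:total}
Assumption~\ref{assu:reg}, {\rm(H)} and the subanalytic case of Assumption~\ref{assu:tame} hold. Moreover, $R$ is convex and $\cE\geqslant\lambda M_2^2-C$ for some $\lambda,C>0$.
\end{assu}

The sublevel sets of $\cE$ are then bounded. By \eqref{eq:power} with $c=\inf\cE$, there exist $\varepsilon_0\in(0,1]$, $c_0>0$ and $\vartheta\in(1/2,1)$ such that
\begin{equation}\label{eq:bottom}
\cE(\mu)\leqslant\inf\cE+\varepsilon_0\quad\Longrightarrow\quad\cD(\mu)\geqslant c_0\left(\cE(\mu)-\inf\cE\right)^{2\vartheta}.
\end{equation}
We define $\kappa>0$ by $1+\kappa=1/(2\vartheta-1)$.

We say that $\rho_0$ is \emph{$(\delta,\varepsilon)$-spread} if $\nu(u,s)\geqslant\delta s^{d-1}$ for all $u\in\Sp$ and all $s\in(0,1]$ with $s\geqslant\varepsilon$. For $\varepsilon>0$, this allows measures with finitely many atoms.

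\begin{thm}\label{thm:rates}
Under Assumption~\ref{assu:total}, let $e_0\in\R$. There is $C>0$, depending only on $\varphi$, $R$ and $e_0$, with the following property. Let $\delta\in(0,1/2]$, and let $\rho_0$ be $(\delta,\delta^C)$-spread with $\cE(\rho_0)\leqslant e_0$. Then $\rho_t$ converges to a global minimizer $\rho_\infty$ and, with $T=C\ln(1/\delta)$, for all $t\geqslant0$,
\begin{align*}
\cE(\rho_{T+t})-\inf\cE&\leqslant C(1+t)^{-1-\kappa},\\
\cW_2(\rho_{T+t},\rho_\infty)\leqslant\ell(T+t,\infty)&\leqslant C(1+t)^{-\kappa/2}.
\end{align*}
\end{thm}

\begin{proof}
We may assume that $e_0>\inf\cE+\varepsilon_0$. Fix $\varrho\geqslant1$ with $\{\cE\leqslant e_0\}\subset\cB_2(\varrho)$, let $L$ and $\varpi$ correspond to $\varrho$, and set $\eta=\varepsilon_0/(6\varrho^2)$.

\emph{Step 1: a negative direction.} Let $\mu,\mu'\in\{\cE\leqslant e_0\}$. By convexity and Euler's identity,
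\[\cE(\mu)-\cE(\mu')\leqslant\int E_\mu\dd\mu-\int E_\mu\dd\mu'\leqslant\frac\varrho2\sqrt{\cD(\mu)}+\varrho^2\Big(-\min_\Sp E_\mu\Big)_+.\]
Optimizing over $\mu'$, we obtain
\begin{equation}\label{eq:negative}
\inf\cE+\varepsilon_0\leqslant\cE(\mu)\leqslant e_0\ \text{ and }\ \cD(\mu)\leqslant\varepsilon_0^2/\varrho^2\quad\Longrightarrow\quad\min_\Sp E_\mu\leqslant-3\eta.
\end{equation}

\emph{Step 2: passing the levels.} Since $\varpi$ is integrable, there are levels $e_0>e_1>\dots>e_J=\inf\cE+\varepsilon_0$ with $L\int_{e_{j+1}}^{e_j}\varpi\leqslant\eta$. Let $t_j$ be the first time at which $\cE(\rho_t)\leqslant e_j$, so that $t_0=0$. Suppose that $t_j<\infty$, and set $\tau=(e_0-\inf\cE)\varrho^2/\varepsilon_0^2$. By \eqref{eq:dissip}, there is $s\in[t_j,t_j+\tau]$ with $\cD(\rho_s)\leqslant\varepsilon_0^2/\varrho^2$.

If $s<t_{j+1}$, then \eqref{eq:negative} and Lemma~\ref{lem:length} show that Lemma~\ref{lem:growth} applies on $[s,t]$ for every $t\in(s,t_{j+1})$. Provided that
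\begin{equation}\label{eq:proviso}
\frac\eta Le^{-Ls}\geqslant\delta^C,
\end{equation}
the spread condition then yields
\[4\eta(t-s)\leqslant\ln(\varrho^2/\delta)+Lds+(d-1)\ln(L/\eta).\]
Therefore, whether or not $s<t_{j+1}$, condition \eqref{eq:proviso} implies $t_{j+1}\leqslant C_1(t_j+\ln(1/\delta))$. Here $C_1\geqslant1$ depends neither on $\delta$, nor on $\rho_0$, nor on $C$.

Choose $C\geqslant(2C_1)^J$ so large that
\[\frac\eta Le^{-L\tau}\delta^{L(2C_1)^J}\geqslant\delta^C\qquad\text{for all }\delta\leqslant1/2.\]
By induction on $j$, \eqref{eq:proviso} holds at each step and $t_j\leqslant(2C_1)^j\ln(1/\delta)$. In particular, $t_J\leqslant T$.

\emph{Step 3: the last level.} For $t\geqslant t_J$, \eqref{eq:bottom} shows that $e(t)=\cE(\rho_t)-\inf\cE$ satisfies $e'\leqslant-c_0e^{2\vartheta}$. Hence $e(t_J+t)\leqslant C_2(1+t)^{-1-\kappa}$. It also gives $\sqrt{\cD(\rho_t)}\leqslant-c_0^{-1/2}e^{-\vartheta}e'$ while $e>0$, so $\ell(t,\infty)\leqslant C_3e(t)^{1-\vartheta}$. Since $(1+\kappa)(1-\vartheta)=\kappa/2$, the result follows after increasing $C$.
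\end{proof}

\subsection{Application to neural networks}\label{sec:networks}

\begin{Example}[homogeneous neurons]
For \eqref{eq:network}--\eqref{eq:loss}, the coordinates of $\varphi$ are the outputs of one neuron on the data, together with $|x|^2$. They are semi-algebraic and $2$-homogeneous, with Lipschitz gradients. The function $R$ is analytic and convex, so Assumption~\ref{assu:total} holds. A non-degenerate centered Gaussian law is $(\delta,0)$-spread for some $\delta>0$. Proposition~\ref{prop:network} thus follows from Theorem~\ref{thm:rates} and from Propositions~\ref{prop:particles} and~\ref{prop:noise} below. For an isotropic Gaussian law of small variance $s^2$, the time $T$ is $O(\ln(1/s))$.

The same applies to the smoothed ReLU neuron $\frac a2\big(w\cdot\xi+\sqrt{(w\cdot\xi)^2+\varepsilon^2|x|^2}\big)$, where $x=(a,w)$ and $\varepsilon>0$. More generally, it applies to any $2$-homogeneous neuron which is analytic on $\Sp$. If $\lambda=0$, Theorem~\ref{thm:main} shows that either $M_2(\rho_t)\to\infty$ or $\rho_t$ converges to a global minimizer.
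\end{Example}

\begin{Example}[bounded activations]
The neuron $a\tanh(w\cdot\xi)$ satisfies (L) and is definable in $\R_{\rm an,exp}$. Take a finite data set, a non-negative convex analytic loss and no regularization. By Theorem~\ref{thm:main}, a solution whose initial condition has full support converges to a global minimizer as soon as one of its moments of order $p>2$ stays bounded.
\end{Example}

The method also applies to some deep architectures, for which the energy is neither convex nor of the form \eqref{eq:energy}. Fix $z_0\in\R^n$ and consider a residual network with $Q$ infinitely wide blocks:
\begin{equation}\label{eq:deep}
z_l=z_{l-1}+\int\varphi_l(x,z_{l-1})\mu(\dd x)\quad(1\leqslant l\leqslant Q),\qquad\cE(\mu)=R(z_Q)+\lambda M_2(\mu)^2.
\end{equation}
The vector $z_l$ collects the hidden states of all the data, and a particle $x$ may contain one neuron of each block. The linear derivative of $\cE$ is
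\[E_\mu(x)=\lambda|x|^2+\sum_{l=1}^Qr_l\cdot\varphi_l(x,z_{l-1}),\]
where $r_Q=\na R(z_Q)$, $r_{l-1}=(I+A_l)^Tr_l$ and $A_l=\int\partial_z\varphi_l(x,z_{l-1})\mu(\dd x)$.

\begin{prop}\label{prop:deep}
Suppose that $\lambda>0$, that $R$ is bounded below, and that $\varphi_l$ is $2$-homogeneous in $x$. Suppose also that $R$ and the $\varphi_l$ are $\mathcal C^1$ with locally Lipschitz gradients, and tame as in Assumption~\ref{assu:tame}. Then Theorem~\ref{thm:Loj} holds for \eqref{eq:deep} with $p=2$. Every solution has finite length and converges to a stationary measure $\rho_\infty$. If $\rho_0$ charges all directions, then $E_{\rho_\infty}\geqslant0$.
\end{prop}

\begin{proof}
For $z,z'$ in a bounded set, homogeneity shows that $H=\varphi_l$ and $H=\partial_z\varphi_l$ satisfy
\[|H(x,z)-H(x',z')|\leqslant C(|x|+|x'|)|x-x'|+C|x|^2|z-z'|.\]
By induction on $l$, the quantities $z_l$, $A_l$ and $r_l$ are therefore Lipschitz functions of $X$ on bounded subsets of $L^2$, where $\mu=\mathrm{Law}(X)$. This gives well-posedness, \eqref{eq:dissip} and \eqref{eq:L}. Solutions are bounded because $\lambda>0$.

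In Lemma~\ref{lem:compress}, replace $\varphi$ by the family of all the functions $\varphi_l(\cdot,z_{l-1})$ and $\partial_z\varphi_l(\cdot,z_{l-1})$, with the $z_l$ computed from $\mu$. We get a measure $\mu'=\sum m_i\delta_{x_i}$ with $Q(n+n^2)+3$ atoms. By induction on $l$, it has the same $z_l$, $A_l$ and $r_l$ as $\mu$. Hence it has the same energy, dissipation and second moment.

Let $F(x_1',x_2',\dots)$ be the value of \eqref{eq:deep} when $\mu$ is replaced by $\sum_i\delta_{x_i'}$. This function is $\mathcal C^1$, and definable on balls. By homogeneity, it satisfies $F=\cE(\mu)$ and $|\na F|^2=\cD(\mu)$ at the point $x_i'=\sqrt{m_i}\,x_i$. This is \eqref{eq:model}. The rest of the proofs of Theorem~\ref{thm:Loj} and of the first two points of Theorem~\ref{thm:main} is unchanged.
\end{proof}

\section{A smooth counter-example}\label{sec:counter}

We now show that tameness cannot be replaced by smoothness.

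\begin{thm}\label{thm:counter}
There exist $2$-homogeneous functions $\Phi:\R^4\to\R^3$ and $V:\R^4\to\R$, of class $\mathcal C^\infty$ away from the origin and with $V(x)\geqslant|x|^2$, a vector $Y\in\R^3$, and a probability measure $\rho_0$ whose support is the unit sphere, such that the gradient flow of
\[\cE(\mu)=\frac12\Big|\int\Phi\,\dd\mu-Y\Big|^2+\int V\dd\mu\]
started from $\rho_0$ satisfies $\lim_{t\to\infty}\cE(\rho_t)\geqslant\inf\cE+1/2$.
\end{thm}

Here the loss is quadratic, $\Phi$ and $V$ have Lipschitz gradients, Sard's theorem applies on the sphere, and the solution is bounded. So all the hypotheses of \cite[Theorem 3.3]{CB18} hold, except convergence.

The idea is the following. One heavy particle follows a spiral valley of a flat function, as in the classical non-convergent gradient flows of \cite{PdM,AMA}. It turns forever and acts as a clock. This clock raises and lowers two wells, located at the poles. When the wells are low, they capture the other particles. When they are high, the captured particles lose more mass than they have gained. The potential always has negative directions, but no significant mass ever builds up there.

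\begin{proof}
\emph{Step 1: construction.} Write the points of $\Sp=\Sp^3$ as $(v\cos\beta,\sin\beta)$, with $v\in\Sp^2$ and $|\beta|\leqslant\pi/2$. On $\Sp^2$ we use Mercator coordinates $(\alpha,\zeta)$, in which the metric is $(\dd\alpha^2+\dd\zeta^2)/\cosh^2\zeta$. Choose smooth functions as follows.
\begin{itemize}
\item $\omega:\Sp^2\to\R^2$ satisfies $|\omega|\leqslant1$, and $\omega=(\cos\alpha,\sin\alpha)$ for $|\zeta|\leqslant1$.
\item $G:\Sp^2\to[0,2]$ vanishes for $\zeta\leqslant0$, and $G=e^{-1/\zeta}\left(\frac54-\cos(1/\zeta-\alpha)\right)$ for $0<\zeta\leqslant1$.
\item $\chi$ and $B$ are even functions of $\beta$ with values in $[0,1]$. We require $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,\frac\pi2]$. We require $B=0$ on $[0,\frac12]$, $B'\geqslant0$ on $[\frac12,1]$ and $B=1$ on $[1,\frac\pi2]$.
\end{itemize}
Fix $\Lambda\geqslant1$ with $\Lambda\sin\frac12\geqslant4\|\chi'\|_\infty+1$, and set $K=1500(\Lambda+7)$ and $b=1-1/K$. On $\Sp$, define
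\[\Phi=\big(1,\ \chi\omega+(KB,0)\big),\qquad V=1+\Lambda\cos^2\beta+\chi G+KbB,\qquad Y=(\Lambda+3,0,0),\]
and extend $\Phi$ and $V$ by homogeneity. Write $\int\Phi\,\dd\rho_t=(M_2(\rho_t)^2,q)$, with $q=(q_1,q_2)$. On $\Sp$, the potential is
\begin{equation}\label{eq:gcounter}
g_t=M_2(\rho_t)^2-\Lambda-2+\Lambda\cos^2\beta+\chi\,(G+q\cdot\omega)+KB\,(q_1+b).
\end{equation}

Choose $\alpha_0\in-\frac\pi2+2\pi\mathbb Z$ with $A:=e^{\alpha_0}\geqslant100K$, and let $j=240e^{4\pi}K$. For a small $\varepsilon>0$, let $\rho_0$ be the sum of the measure with density $\varepsilon|\beta|^j$ on $\Sp$ and of an atom carrying the remaining mass. The atom is placed at $\beta=0$, $\alpha=\alpha_0$, $1/\zeta=\alpha_0+\frac12$.

Let $m_t$ and $m_t'$ be the contributions of the atom and of the other particles to $M_2(\rho_t)^2$. The atom stays on $\{\beta=0\}$, since $g_t$ is even in $\beta$. Denote its coordinates by $(\alpha_t,\zeta_t)$, with $\alpha_t$ lifted to $\R$, and set $s_t=1/\zeta_t$, $\gamma_t=s_t-\alpha_t$ and $\omega_t=(\cos\alpha_t,\sin\alpha_t)$. Let $t_*$ be the first time at which one of the inequalities
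\begin{equation}\label{eq:boot}
\frac1{10}<\gamma_t<\frac\pi4,\qquad|m_t-1|<\frac1{4K},\qquad(1+K)m_t'e^{s_t}<\frac1{100}
\end{equation}
fails. For small $\varepsilon$, we have $t_*>0$. We will show that $t_*=\infty$. In Steps 2 and 3, $t\leqslant t_*$.

\emph{Step 2: the clock.} As long as $\zeta_t\in(0,1/2]$, we have $q=m_t\omega_t+q'$ with $|q'|\leqslant(1+K)m_t'$. The term $m_t\omega_t\cdot\omega$ has zero gradient at the position of the atom. With $k=\cosh^2\zeta_t\in[1,2]$, equation \eqref{eq:polar} thus gives
\[\dot\alpha=ke^{-s}(\sin\gamma+p_t),\qquad\dot s=ks^4e^{-s}\Big(\frac54-\cos\gamma-\sin\gamma\Big),\]
where $|p_t|\leqslant e^s|q'|\leqslant1/100$. Therefore $\frac{\dd}{\dd t}e^{\alpha}=ke^{-\gamma}(\sin\gamma+p_t)$, and
\begin{equation}\label{eq:clock}
\frac1{30}\leqslant\frac{\dd}{\dd t}e^{\alpha_t}\leqslant2.
\end{equation}
In particular $s_t\geqslant\alpha_0\geqslant2$, so $\zeta_t$ does stay in $(0,1/2]$. Next,
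\[\dot\gamma=ke^{-s}\Big[s^4\Big(\frac54-\cos\gamma-\sin\gamma\Big)-\sin\gamma-p_t\Big]\]
is positive when $\gamma=1/10$ and negative when $\gamma=\pi/4$. Also, by \eqref{eq:polar} and \eqref{eq:gcounter},
\begin{equation}\label{eq:mass}
\dot m=-4m\left(2(m-1)+G+m'+q'\cdot\omega_t\right),\qquad|G+m'+q'\cdot\omega_t|\leqslant3e^{-s}<\frac1{2K}.
\end{equation}
So the first two conditions of \eqref{eq:boot} cannot fail at $t_*$.

We also have $|q-\omega_t|\leqslant1/(2K)$. This has two consequences. First, $q_1+b\geqslant\one_{\cos\alpha_t\geqslant0}-2/K$, so that \eqref{eq:gcounter} gives
\begin{equation}\label{eq:lower}
g_t\geqslant KB(\beta)\one_{\cos\alpha_t\geqslant0}-\Lambda-6\qquad\text{on }\Sp.
\end{equation}
Second, $q_1+b\leqslant0$ whenever $\alpha_t$ is within $K^{-1/2}$ of $\pi+2\pi\mathbb Z$. We call such a time interval a \emph{window}. By \eqref{eq:clock}, a window lasts at least $A/\sqrt K\geqslant1$.

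Let $I(t)$ be the time spent with $\cos\alpha\geqslant0$ before $t$. By the choice of $\alpha_0$, the set $\{z:\cos\ln z\geqslant0\}$ occupies a fraction at least $1/(1+e^\pi)$ of every interval $[A,z']$. Hence \eqref{eq:clock} gives
\begin{equation}\label{eq:fraction}
I(t)\geqslant\frac{t}{60(1+e^\pi)}\geqslant\frac t{1500}.
\end{equation}

\emph{Step 3: the other particles.} By symmetry, consider a particle starting at a latitude $\beta_0>0$. Its latitude solves
\[\dot\beta=\Lambda\sin2\beta-\chi'(\beta)(G+q\cdot\omega)-KB'(\beta)(q_1+b).\]
Since $|G+q\cdot\omega|\leqslant4$, the choice of $\Lambda$ gives $\dot\beta\geqslant\beta$ on $(0,\frac12]$. During a window, $\dot\beta\geqslant1$ on $[\frac12,1]$. At all times, $\dot\beta>0$ at $\beta=\frac12$ and at $\beta=1$, so these two latitudes can only be crossed upwards.

Thus $\beta\geqslant\frac12$ after the time $t_1=\ln(2/\beta_0)$, and $\beta\geqslant1$ after the next complete window. This window ends before $\alpha$ exceeds $\alpha_{t_1}+4\pi$. By \eqref{eq:clock}, it ends before the time
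\[\tau=30e^{4\pi}(A+2t_1).\]
Hence $B(\beta)=1$ at all times in $[\tau,t_*]$. By \eqref{eq:lower} and \eqref{eq:fraction}, along this particle and for every $t\leqslant t_*$,
\[\int_0^tg_u(U_u)\,\dd u\geqslant K(I(t)-\tau)-(\Lambda+6)t\geqslant t-K\tau.\]
By \eqref{eq:polar}, $|X_t|^2\leqslant e^{4K\tau-4t}=C\beta_0^{-j}e^{-4t}$. Integrating against the density $\varepsilon|\beta_0|^j$, we get $m_t'\leqslant C'\varepsilon e^{-4t}$, where $C'$ depends neither on $\varepsilon$ nor on $t_*$. On the other hand, $e^{s_t}\leqslant3(A+2t)$ by \eqref{eq:clock}. For $\varepsilon$ small enough, the third condition of \eqref{eq:boot} cannot fail either. Therefore $t_*=\infty$.

\emph{Step 4: conclusion.} As $t\to\infty$, we have $m_t'\to0$ and $s_t\to\infty$, so $m_t\to1$ by \eqref{eq:mass}. Hence $M_2(\rho_t)\to1$, $|q|\to1$ and $\int V\dd\rho_t\to1+\Lambda$. Let $\mu$ be the uniform measure on the two points of $\Sp$ with $\beta=\zeta=0$ and $\alpha\in\{0,\pi\}$. It satisfies $M_2(\mu)=1$, $q=0$ and $\int V\dd\mu=1+\Lambda$. Thus $\cE(\rho_t)\to\cE(\mu)+1/2$.
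\end{proof}

\begin{rem}
The initial condition above has an atom, which is allowed both in \cite{CB18} and in Theorem~\ref{thm:main}. We do not know whether there is a counter-example with an absolutely continuous $\rho_0$.
\end{rem}

\section{Interacting particles and positive temperature}\label{sec:particles}

\subsection{Settings and results}

The $N$-particle system at zero temperature is
\begin{equation}\label{eq:particles}
\dot x_t^i=-\na E_{\pi_t}(x_t^i),\qquad\pi_t=\frac1N\sum_{i=1}^N\delta_{x_t^i}.
\end{equation}
This is the gradient flow of a network of width $N$, and $(\pi_t)$ is itself a solution of \eqref{eq:MV} with $\sigma=0$.

\begin{prop}\label{prop:particles}
Under Assumption~\ref{assu:total}, let $\rho_0$ be $(\delta_0,0)$-spread for some $\delta_0>0$, with $\int e^{a|x|^2}\dd\rho_0<\infty$ for some $a>0$. Let the $x_0^i$ be independent with law $\rho_0$. There exist $C,c,h_0>0$ such that, for every $N$, the following holds with probability at least $1-Ce^{-cN}$.
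\begin{enumerate}
\item The measure $\pi_t$ converges to a global minimizer $\pi_\infty$ of $\cE$ over $\cP_2(\R^d)$ and, for all $t\geqslant0$,
\[\cE(\pi_t)-\inf\cE\leqslant C(1+t)^{-1-\kappa},\qquad\cW_2(\pi_t,\pi_\infty)\leqslant C(1+t)^{-\kappa/2}.\]
\item Propagation of chaos is uniform in time:
\[\sup_{t\geqslant0}\cW_2(\pi_t,\rho_t)\leqslant C\left[\ln\left(2+\cW_2(\pi_0,\rho_0)^{-1}\right)\right]^{-\kappa/2}.\]
\item For every step size $h\leqslant h_0$, the $k$-th iterate of the explicit Euler scheme for \eqref{eq:particles} has energy at most $\inf\cE+C(1+kh)^{-1-\kappa}$.
\end{enumerate}
\end{prop}

For $\sigma>0$, let $\rho_t^\sigma$ be the law of the solution of
\[\dd Z_t=-\na E_{\rho_t^\sigma}(Z_t)\,\dd t+\sqrt2\,\sigma\,\dd W_t,\qquad Z_0\sim\rho_0,\]
where $W$ is a Brownian motion. It solves \eqref{eq:MV}.

\begin{prop}\label{prop:noise}
Under Assumption~\ref{assu:total}, let $\rho_0\in\cP_2(\R^d)$ be $(\delta_0,0)$-spread for some $\delta_0>0$. There exist $C,\sigma_0>0$ such that, for all $\sigma\leqslant\sigma_0$ and $t\geqslant0$,
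\[\cE(\rho_t^\sigma)-\inf\cE\leqslant C\left((1+t)^{-1-\kappa}+\sigma\right).\]
\end{prop}

In particular, an accuracy of order $\sigma$ is reached in a time $o(1/\sigma)$. The bounds based on log-Sobolev inequalities give in general a time which is exponential in $1/\sigma^2$.

\subsection{Proofs}

\begin{proof}[Proof of Proposition~\ref{prop:particles}]
Let $e_0$ be the supremum of $\cE$ over $\cB_2(M_2(\rho_0)+1)$. By Cram\'er's bound, $\cE(\pi_0)\leqslant e_0$ outside an event of exponentially small probability. Let $\delta=\min(1/2,4^{1-d}\delta_0/2)$, and let $\varepsilon=\delta^{C_0}$, where $C_0$ is the constant of Theorem~\ref{thm:rates}.

Fix a finite $\varepsilon/2$-net of $\Sp$. Consider the finitely many caps which are centered on this net and have a radius $2^{l-1}\varepsilon\leqslant1$, with $l\geqslant0$ an integer. For each of them, the quantity $\nu$ computed with $\pi_0$ is an average of independent non-negative variables. So it is at least half of its expectation, outside an event of exponentially small probability. Every cap of radius $s\in[\varepsilon,1]$ contains one of these caps with radius at least $s/4$. Thus, with probability at least $1-Ce^{-cN}$, $\pi_0$ is $(\delta,\varepsilon)$-spread and $\cE(\pi_0)\leqslant e_0$. On this event, Theorem~\ref{thm:rates} gives the first point, with constants independent of $N$.

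For the second point, let $w=\cW_2(\pi_0,\rho_0)$. Couple the initial conditions optimally. Both solutions stay in a fixed ball, so Gr\"onwall's lemma gives $\cW_2(\pi_t,\rho_t)\leqslant e^{C_1t}w$. After any time $t_0$, both solutions have length at most $C(1+t_0)^{-\kappa/2}$. Hence
\[\sup_t\cW_2(\pi_t,\rho_t)\leqslant e^{C_1t_0}w+2C(1+t_0)^{-\kappa/2}.\]
We take $t_0=\ln(1/w)/(2C_1)$ if $w<1$. If $w\geqslant1$, the bound is trivial.

For the third point, endow $(\R^d)^N$ with the norm $(\frac1N\sum|x^i|^2)^{1/2}$. The gradient of the energy is bounded and Lipschitz on balls, uniformly in $N$. So, for $h$ small independently of $N$, each step decreases the energy by at least $h\cD/2$, and the scheme is within $O(h)$ of the flow on bounded time intervals. By the first point, the excess energy $\epsilon_k$ of the $k$-th iterate is therefore at most $\varepsilon_0$ once $kh$ exceeds a constant. From then on, \eqref{eq:bottom} gives $\epsilon_{k+1}\leqslant\epsilon_k-\frac12c_0h\epsilon_k^{2\vartheta}$. By convexity of $u\mapsto u^{1-2\vartheta}$, as long as $\epsilon_{k+1}>0$,
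\[\epsilon_{k+1}^{1-2\vartheta}-\epsilon_k^{1-2\vartheta}\geqslant\tfrac12(2\vartheta-1)c_0h.\]
Summing over $k$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:noise}]
The drift is Lipschitz on bounded subsets of $L^2$, so the solution exists and is unique as long as its second moment stays bounded. Set $e(t)=\cE(\rho_t^\sigma)-\inf\cE$. By Theorem~\ref{thm:rates}, there is $T$ such that the zero-temperature solution satisfies $\cE(\rho_T)\leqslant\inf\cE+\varepsilon_0/4$. Couple the two dynamics with the same initial position. For small $\sigma$, Gr\"onwall's lemma gives $\cW_2(\rho_t^\sigma,\rho_t)\leqslant C_T\sigma$ on $[0,T]$. Hence, for small $\sigma$, $e$ is bounded on $[0,T]$ uniformly in $\sigma$, and $e(T)\leqslant\varepsilon_0/2$.

Since $\na\varphi$ is globally Lipschitz, the mollifications of $\varphi$ have uniformly bounded Laplacians. We apply It\^o's formula to them and pass to the limit. This shows that $t\mapsto\varphi(\rho_t^\sigma)$ is locally Lipschitz, with derivative $-\int\na\varphi\,\na E_{\rho_t^\sigma}\dd\rho_t^\sigma+O(\sigma^2)$. By \eqref{eq:bottom}, as long as $e\leqslant\varepsilon_0$,
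\[e'\leqslant-\cD(\rho_t^\sigma)+C_1\sigma^2\leqslant-c_0e^{2\vartheta}+C_1\sigma^2\qquad\text{almost everywhere}.\]
Let $e_\sigma=(2C_1\sigma^2/c_0)^{1/(2\vartheta)}$. For small $\sigma$, we have $e_\sigma\leqslant\min(C\sigma,\varepsilon_0/2)$. Moreover $e'\leqslant-\frac12c_0e^{2\vartheta}$ whenever $e_\sigma\leqslant e\leqslant\varepsilon_0$. So $e$ stays below $\varepsilon_0$ after time $T$, the solution is global, and
\[e(T+t)\leqslant\max\left(e_\sigma,\ C(1+t)^{-1-\kappa}\right)\qquad\text{for all }t\geqslant0.\qedhere\]
\end{proof}

\end{document}
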